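\documentclass[11pt,a4paper]{amsart}
\usepackage[centering, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\A}{\mathbf{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wscr}{\mathscr{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\half}{\tfrac{1}{2}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

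\begin{document}

\title{Better than Square-Root Equidistribution on the Modular Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalised Lindel\"of hypothesis implies that the mass of a Hecke--Maa\ss{} cusp form $g$ on $\SL_2(\Z)\backslash\Hb$ lies within Wasserstein distance $O(t_g^{-1/2+\e})$ of the Haar measure, and that the closed geodesics of discriminant $D$ lie within $O(D^{-1/4+\e})$. We prove unconditionally that the typical distances are smaller than the square-root scales $t_g^{-1/2}$ and $D^{-1/4}$. On average they are $O(t_g^{-1/2}(\log\log t_g)^{-1/4})$ and $O(D^{-1/4}(\log\log D)^{-1/4})$, although the square-root scales are the true orders of magnitude in mean square. In particular, the Gaussian law predicted for quantum fluctuations fails for every Lipschitz observable on the modular surface. The saving comes from critical multiplicative chaos in the continuous spectrum.
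\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Wasserstein Distance and Square-Root Cancellation}

Let $\Gamma=\SL_2(\Z)$, let $dA$ be the hyperbolic area form, and let $d\nu=\frac{3}{\pi}\,dA$ be the probability Haar measure on $\Gamma\backslash\Hb$. We write $\nu(F)$ for $\int F\,d\nu$, and likewise for other measures. By Kantorovich--Rubinstein duality, the $1$-Wasserstein distance between two probability measures is
\[\Wscr_1(\nu_1,\nu_2)=\sup_F|\nu_1(F)-\nu_2(F)|,\]
where $F$ runs over all real $1$-Lipschitz functions on $\Gamma\backslash\Hb$, bounded or not.

We study two families of measures. For a fundamental discriminant $D>1$, let $\nu_D$ be normalised arc length on the union of the oriented closed geodesics of discriminant $D$. Let $\BB$ be an orthonormal basis of Hecke--Maa\ss{} cusp forms, and for $g\in\BB$ with Laplacian eigenvalue $\frac14+t_g^2$ let $d\nu_g=|g|^2\,dA$. Duke \cite{Duk88} proved that $\nu_D\to\nu$, and Lindenstrauss and Soundararajan \cite{Lin06,Sou10} proved that $\nu_g\to\nu$. Humphries obtained the following rates.

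\begin{theorem}[{Humphries \cite[Section 1.3]{Hum25}}]
We have that $\Wscr_1(\nu_D,\nu)\ll_\e D^{-1/12+\e}$. Under the generalised Lindel\"of hypothesis,
\begin{equation}\label{eqn:GLH}
\Wscr_1(\nu_D,\nu)\ll_\e D^{-\frac14+\e},\qquad \Wscr_1(\nu_g,\nu)\ll_\e t_g^{-\frac12+\e}.
\end{equation}
\end{theorem}

Unconditional logarithmic rates of equidistribution for $\nu_g$ have since been obtained by Huang, Thorner, and Zenz \cite{Hua26,Tho26,Zen26}.

The exponents in \eqref{eqn:GLH} express square-root cancellation, and they are attained in mean square. For suitable fixed $F$, the fluctuations
\begin{equation}\label{eqn:fluct}
D^{\frac14}(\nu_D(F)-\nu(F)),\qquad t_g^{\frac12}(\nu_g(F)-\nu(F))
\end{equation}
have positive limiting variances, with natural weights. This is due to Luo, Rudnick, and Sarnak \cite{LRS09} for geodesics, and to Zhao and Sarnak \cite{Zha10,SZ19}, following Luo and Sarnak \cite{LS95,LS04}, for cusp forms. For a generic chaotic system, the second quantity in \eqref{eqn:fluct} is predicted to have a Gaussian limiting distribution \cite{FP86,EFK95}.

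\subsection{Beyond Square-Root Cancellation}

We show that almost every member of either family is closer to $\nu$ than the variance suggests, for all Lipschitz functions at once. All of our results are unconditional.

\subsubsection{Equidistribution of Closed Geodesics}

Below, $D$ runs over positive fundamental discriminants and $\chi_D$ is the associated quadratic character. The weight $L(1,\chi_D)$ is proportional to the total length of the geodesics divided by $\sqrt D$.

\begin{theorem}\label{thm:Duke}
For $0<q<2$ and large $X$, we have that
\[\frac1X\sum_{1<D\le X}\left(L(1,\chi_D)\,D^{\frac14}\,\Wscr_1(\nu_D,\nu)\right)^q\ll_q(\log\log X)^{-\frac q4}.\]
For $q=2$, the left-hand side is $\asymp1$.
\end{theorem}

\subsubsection{Mass Equidistribution of Hecke--Maa\ss{} Cusp Forms}

There are $\asymp T^2$ forms $g\in\BB$ with $t_g\le T$.

\begin{theorem}\label{thm:QUE}
For large $T$, we have that
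\[\frac1{T^2}\sum_{t_g\le T}t_g^{\frac12}\,\Wscr_1(\nu_g,\nu)\ll(\log\log T)^{-\frac14}.\]
More generally, for $0<q<2$,
\[\frac1{T^2}\sum_{t_g\le T}L(1,\ad g)^{q-1}\left(t_g^{\frac12}\,\Wscr_1(\nu_g,\nu)\right)^q\ll_q(\log\log T)^{-\frac q4},\]
while for $q=2$ the left-hand side is $\asymp1$.
\end{theorem}

Since $L(1,\chi_D)$ has a limiting distribution on $(0,\infty)$ \cite{GS03}, Markov's inequality gives the following.

\begin{corollary}
Let $\psi$ be any function tending to infinity. Outside sets of $D$ and of $g$ of density zero,
\[\Wscr_1(\nu_D,\nu)\le\frac{\psi(D)}{D^{1/4}(\log\log D)^{1/4}},\qquad\Wscr_1(\nu_g,\nu)\le\frac{\psi(t_g)}{t_g^{1/2}(\log\log t_g)^{1/4}}.\]
In particular, for every Lipschitz function $F$, both fluctuations \eqref{eqn:fluct} converge in distribution to $0$.
\end{corollary}

Thus no Lipschitz observable has a nondegenerate Gaussian limit at the scale of the variance, and the variance is carried by a set of density zero.

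\begin{remark}
We do not improve the known bounds for an individual $D$ or $g$. We expect the exponent of $\log\log$ to be sharp, as it is for random multiplicative functions \cite{Har20}, but we do not prove a matching lower bound for $q<2$. There is no analogous result for Heegner points, since a measure supported on $h$ points is at distance $\gg h^{-1/2}$ from $\nu$.
\end{remark}

\subsection{The Method and Related Work}

As in \cite{Hum25}, we smooth a Lipschitz function and expand it spectrally. The squares of the cuspidal Weyl sums are central $L$-values. These are usually much smaller than their mean, and we show this by a simple form of the method of Radziwi\l\l{} and Soundararajan \cite{RS15}; compare \cite{Siu16} for holomorphic forms.

The main difficulty is the continuous spectrum. The Berry--Esseen inequality of \cite{Hum25} bounds its contribution by the mean square of an $L$-function along the critical line, which loses a logarithm on average. We instead keep the oscillation along this line. This leads to smooth sums of $\chi_D(m)$ or $\lambda_g(m^2)$ whose length is the square root of the conductor.

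Harper discovered that such sums exhibit better than square-root cancellation, for random multiplicative functions \cite{Har20} and for Dirichlet characters to a prime modulus \cite{Har23}. His results were extended to sums of Hecke eigenvalues by Xu and Zheng \cite{XZ26}, who also discuss quadratic characters, and by Hamdan, Leung, and Wong \cite{HLW26}. We follow Harper's strategy of conditioning on the small primes by means of short polynomials and comparing with critical multiplicative chaos.

At our length, the second moment has off-diagonal main terms as large as the diagonal, as in \cite{Sou00,Kha10}, so the family does not agree with its random model. We show that these terms depend only on the product of the lengths of the two sums. The functional equation then converts them into diagonal terms; see \eqref{eqn:key}.

\section{Tools}

Throughout, $T$ is large, $e(y)=e^{2\pi iy}$, and \emph{negligible} means $O_A(T^{-A})$ for every $A$. The letter $f$ denotes an element of $\BB$. Its Satake parameters at $p$ are at most $p^\theta$ in modulus with $\theta=\frac7{64}$ \cite{Kim03}, and $t_f^{-\e}\ll L(1,\ad f)\ll t_f^\e$ \cite{HL94,Li10}. We also have $L(\half,f)\ge0$ and, by \cite{Li10,Mot97},
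\begin{equation}\label{eqn:standard}
\sum_p\frac{1+\lambda_f(p)^2}{p^{1+\e}}\le\e\log t_f+O_\e(1),\qquad\sum_{t_f\le Y}L(\half,f)\ll Y^{2+\e}.
\end{equation}
The set $\BB^+$ of $f$ with $L(\half,f)>0$ is nonempty and consists of even forms \cite{Mot97}. The approximate functional equation and the quadratic large sieve \cite{HB95} give, for $\half\le\Re(s)\le1$,
\begin{equation}\label{eqn:HB}
\sum_{D\le Y}|L(\half+it,\chi_D)|^2\ll\big(Y+\sqrt{Y|t|}\big)^{1+\e},\qquad\sum_{D\le Y}|L(s,f\otimes\chi_D)|^2\ll\big(Y(t_f+|s|)\big)^{1+\e},
\end{equation}
where $D=1$ is allowed. In the second bound, \eqref{eqn:standard} takes the place of the Ramanujan conjecture.

\subsection{The Two Families and Their Random Models}

We treat the geodesic family $\GG$ and the Maa\ss{} family $\MM$ together, with the following notation.
\[\begin{array}{c|cccccc}
&\omega&x_\omega&\xi_\omega(\ell)&L_\omega(s)&L_\omega(s,f)&\text{weight}\\ \hline
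\GG&D&\sqrt D&\chi_D(\ell)&L(s,\chi_D)&L(s,f\otimes\chi_D)&1\\
\MM&g&\frac1\pi(1+t_g^2)^{1/2}&\lambda_g(\ell^2)&L(s,\ad g)&L(s,\ad g\otimes f)&L(1,\ad g)^{-1}
\end{array}\]
We often omit the subscript $\omega$. We adjoin to $\MM$ the Eisenstein series $E(\cdot,\half+i\tau)$, with their Hecke eigenvalues and $L$-functions and with the positive measure that they carry in the Kuznetsov formula. By \cite{Li10} and convexity,
\begin{equation}\label{eqn:convexity}
L_\omega(\half+it)\ll x^{\frac12+\e}(1+|t|),\qquad L_\omega(1+\e+it,f)\ll(xt_f)^\e,
\end{equation}
and $L_\omega(1)\ll x^\e$ for $\omega=D$ or $g$.

Let $\varpi(y)=e^{-y-1/y}$. We write $\A[\Phi]$ for the weighted sum of $c_T\varpi(x_\omega/T)\Phi(\omega)$ over the family, and $\|\Phi\|_q=\A[|\Phi|^q]^{1/q}$. Here $c_T\asymp T^{-2}$ is chosen so that the main term of $\A[1]$ in Section \ref{sec:summation} equals $1$. Members with $x\notin[T^{1-\e},T^{1+\e}]$ always contribute negligibly, and we ignore them without comment.

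In the \emph{random model}, with expectation $\E$, the function $\xi$ is multiplicative and independent at distinct primes.
\begin{itemize}
\item For $\GG$, it is completely multiplicative, and $\xi(p)$ is $0$ with probability $\frac1{p+1}$ and is otherwise a uniform random sign.
\item For $\MM$, we put $\xi(p^j)=\sin((2j+1)\vartheta_p)/\sin\vartheta_p$ with $\vartheta_p$ distributed by the Sato--Tate law. The $\xi(\ell)$ are then orthonormal.
\end{itemize}
The parameter $x$ is independent of $\xi$. Its law is proportional to $\varpi(x/T)x\,dx$ for $\GG$, and to $\varpi(x/T)t\tanh(\pi t)\,dt$ with $x=\frac1\pi(1+t^2)^{1/2}$ for $\MM$. The Euler factors $L_p(s)$ and $L_p(s,f)$ are the same functions of $\xi(p)$ as in the family. In both models, $|\xi(p)|\le3$, $\E\xi(p)=0$, and $\E\xi(p)^2=1+O(1/p)$.

Write $L_\omega(s)/\zeta(2s)=\sum_mb(m)m^{-s}$. For $\MM$ we have $b=\xi$. For $\GG$ we have $b(p)=\xi(p)$, $b(p^2)=\xi(p)^2-1$, and $b(p^j)=0$ for $j\ge3$, and the Gram matrix of $1,b(p),b(p^2)$ has norm $1+O(p^{-2})$. Taking tensor products, we obtain in both models
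\begin{equation}\label{eqn:orth}
\E\Big|\sum_mc_mb(m)\Big|^2\ll\sum_m|c_m|^2.
\end{equation}

\subsection{Weyl Sums}

For $\omega=D$ or $g$, define the signed measure $\sigma_\omega=x^{1/2}L_\omega(1)(\nu_\omega-\nu)$.

\begin{lemma}
For $t_f\le x$, we have that
\begin{equation}\label{eqn:Weylcusp}
|\sigma_\omega(f)|^2\asymp\frac{L(\half,f)L_\omega(\half,f)}{t_fL(1,\ad f)}.
\end{equation}
For $\Re(s)=\half$, we have that
\begin{equation}\label{eqn:WeylEis}
\sigma_\omega(E(\cdot,s))=R_\omega(s)L_\omega(s)\gamma(s),\qquad\gamma(s)\coloneqq\frac{\Gamma(\frac s2)^2\zeta(s)}{2\Gamma(s)\zeta(2s)}.
\end{equation}
Here $R_\omega(s)\pi^{-s/2}\Gamma(\frac s2)L_\omega(s)$ is invariant under $s\mapsto1-s$, and
\begin{equation}\label{eqn:R}
R_\omega(s)=x^{s-\frac12}\big(1+O(|s|^3x^{-2})\big)\qquad\text{for }|s|\le x^{3/5}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Stirling's formula and the identities of Waldspurger and Watson, as recorded in \cite[Section 4]{Hum25}. Since $\nu(E(\cdot,s))=0$, the second is Hecke's formula, with $R_D(s)=x^{s-1/2}$, or the Rankin--Selberg formula, with
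\[R_g(s)=x^{\frac12}\pi^{1-s}\,\frac{\Gamma(\frac s2+it_g)\Gamma(\frac s2-it_g)}{|\Gamma(\half+it_g)|^2}.\]
The terms of order $1/t_g$ in the two Stirling expansions cancel, which gives \eqref{eqn:R}.
\end{proof}

It follows that $L_\omega(\half,f)\ge0$ for $f\in\BB^+$. This also holds for the Eisenstein members of $\MM$, where $L_\omega(\half,f)=L(\half,f)|L(\half+2i\tau,f)|^2$. These members satisfy the same functional equation as the cusp forms.

We now define the sums that control the continuous spectrum. For $n\in\Z$, put $N=1+|n|$ and
\[k_n(s)=\frac{|\Gamma(\frac14+\frac{in}2)|}{N}\cdot\frac{(s-\half)\pi^{-s/2}e^{(s-\frac12-in)^2}}{\Gamma(\frac{1-s}2)}.\]
This function is entire, vanishes at $s=\half$ and $s=1$, and is $O_\sigma(N^{\sigma/2-1/4}e^{-3(t-n)^2/4})$ at $s=\sigma+it$. Moreover, $|k_n(\half+it)|\asymp|t|/N$ for $|t-n|\le1$. For $u\in\R$, define
\begin{equation}\label{eqn:Theta}
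\Theta_n(u)=\frac1{2\pi}\int_{\R}k_n(\half+it)L_\omega(\half+it)(xe^u)^{it}\,dt.
\end{equation}
Then $\overline{\Theta_n(u)}=\Theta_{-n}(u)$. The substitution $s\mapsto1-s$ takes $k_nR_\omega L_\omega$ to $-k_{-n}R_\omega L_\omega$. Hence \eqref{eqn:convexity} and \eqref{eqn:R} give, uniformly in $u$ and $N\le T^{1/100}$,
\begin{equation}\label{eqn:FE}
\Theta_n(u)=-\Theta_{-n}(-u)+O(T^{-1}).
\end{equation}

Let $V_n$ and $V_n^\sharp$ be the inverse Mellin transforms of the entire functions $k_n(s)$ and $k_n(s)\zeta(2s)$. Both decay rapidly outside $[N^{-2},N^2]$, and each application of $v\frac{d}{dv}$ costs a factor $O(N)$. Write $L_\omega(s)=\sum_ma(m)m^{-s}$ and $z=xe^u$. Shifting the contour gives
\begin{equation}\label{eqn:series}
\Theta_n(u)=\frac1{\sqrt z}\sum_ma(m)V_n\Big(\frac mz\Big)=\frac1{\sqrt z}\sum_mb(m)V_n^\sharp\Big(\frac mz\Big).
\end{equation}
For Eisenstein members there are also residues at $1\pm2i\tau$, which are negligible for $u\le\log T$. In the random model, we define $\Theta_n(u)$ by \eqref{eqn:series}.

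\subsection{Summation Formul\ae}\label{sec:summation}

\begin{lemma}\label{lem:Kuznetsov}
Consider the family $\MM$. Let $Z\le T^{1/10}$, and let $\phi(x)$ be a superposition, of total mass $T^{O(1)}$, of powers $(x/T)^s$ with $\Re(s)\ll1$ and $T^\e(1+|s|)\le Z$. For positive integers $a,b\le T^{10}$ and $Z^3\sqrt{ab}\,T^{-2}\le C\le T^{20}$, up to a negligible error,
\[\A[\lambda_\omega(a)\lambda_\omega(b)\phi(x)]=1_{a=b}\,\E\phi(x)+\sum_{c\le C}\frac{S(a,b;c)}c\sum_\pm e\Big(\pm\frac{2\sqrt{ab}}c\Big)H_\phi^\pm\Big(\frac{\sqrt{ab}}c\Big).\]
Here $H_\phi^\pm$ is linear in $\phi$, is independent of $a,b,C$, and satisfies
\[\Big(y\frac d{dy}\Big)^jH_\phi^\pm(y)\ll_j\frac ZT\Big(1+\frac{Z^2y}{T^2}\Big)^j\,\E|\phi(x)|.\]
\end{lemma}

\begin{proof}
Apply the Kuznetsov formula \cite[Theorem 16.3]{IK04} to $h(t)=\varpi(x/T)\phi(x)$ with $x=\frac1\pi(1+t^2)^{1/2}$. In the strip $|\Im(t)|\le\frac34$ we have $|\arg x|<\frac\pi4$ and $\arg x\ll1/|x|$, so that $h$ is holomorphic, rapidly decaying, and $O(T^{O(1)})$ there. At $y=\sqrt{ab}/c$, the Bessel transform is a constant multiple of
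\[c_T\int_\R\cos(4\pi y\cosh v)\,\widetilde h(v)\,dv,\qquad\widetilde h(v)=\int_\R\cos(2tv)h(t)\,t\tanh(\pi t)\,dt.\]
We have $\widetilde h\ll T^2\E|\phi|$, and integration by parts shows that the range $|v|>Z/T$ is negligible. We discard this range and extract the factors $e(\pm2y)$. This defines $H^\pm_\phi$ and gives the stated bounds.

If $y\le T^2/Z^3$, we expand $e(\pm2y(\cosh v-1))$ in a Taylor series in $v$. The moments of $\widetilde h$ are multiples of derivatives of $h(t)t\tanh(\pi t)$ at $0$, so the transform is negligible. Finally, a contour shift in the Bessel transform bounds it by $T^{O(1)}y^{3/4}$, which with Weil's bound disposes of very large $c$.
\end{proof}

For $\GG$, let $\DD$ be the set of positive integers congruent to $1$ modulo $4$ or to $8$ or $12$ modulo $16$. Each $D\in\DD$ is $D^*r^2$ with $r$ odd and $D^*$ fundamental or $1$, and we let $\chi_D$ be the Kronecker symbol. Apart from the negligible term $D=1$,
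\begin{equation}\label{eqn:sieve}
\sum_{D\text{ fundamental}}=\sum_{a\text{ odd}}\mu(a)\sum_{D\in\DD,\ a^2\mid D}.
\end{equation}
For $\Phi(D)=c_T\varpi(\sqrt D/T)\phi(\sqrt D)$, Poisson summation gives
\begin{equation}\label{eqn:Poisson}
\sum_{D\in\DD,\ a^2\mid D}\chi_D(m)\Phi(D)=\frac1{16a^2\sqrt m}\sum_{k\in\Z}\tau_{a,k}(m)\,\widehat\Phi\Big(\frac k{16a^2m}\Big),
\end{equation}
where $\tau_{a,k}(m)=m^{-1/2}\sum_{d=1}^{16m}1_\DD(a^2d)\chi_{a^2d}(m)e(\frac{kd}{16m})$.

\begin{lemma}\label{lem:Gauss}
The terms $k=0$ in \eqref{eqn:Poisson}, summed against $\mu(a)$ over odd $a\le A$, give
\[\E[\xi(m)\phi(x)]+O\big(1_{m=\square}\,A^{-1}\,\E|\phi(x)|\big).\]
For $k\ne0$, there are $O(1)$ Dirichlet characters $\psi$ modulo $16|k|$ such that
\begin{align*}
\sum_{m_1,m_2}\frac{\tau_{a,k}(m_1m_2\ell)}{m_1^{s_1}m_2^{s_2}}&=\sum_\psi L(s_1,\psi)L(s_2,\psi)K_\psi(s_1,s_2),\\
\sum_m\frac{\tau_{a,k}(m\ell)\lambda_f(m)}{m^s}&=\sum_\psi L(s,f\otimes\psi)K_\psi(s),
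\end{align*}
where the $K_\psi$ are holomorphic and $O((a|k|\ell)^2)$ when the real parts are at least $\frac23$.
\end{lemma}

\begin{proof}
Write $m=2^vm'$ with $m'$ odd, and factor the sum over $d$ by the Chinese remainder theorem. The factor at $2$ vanishes unless $2^v\mid k$. In that case it is $O(2^v)$ and depends on $m'$ only modulo $16$. Up to a root of unity depending on $v$ and on $m'$ modulo $8$, the odd factor is $1_{(a,m')=1}G_k(m')$, where $G_k$ is the multiplicative Gauss sum of \cite[Lemma 2.3]{Sou00}.

If $k=0$, the product vanishes unless $m$ is a square. Then $G_0(m')=\varphi(m')$, and the factor at $2$ is $6$ if $v=0$ and $4\cdot2^v$ otherwise. Summing over $a$ produces the factor $\prod_{p\mid m}\frac p{p+1}=\E\xi(m)$, which proves the first claim.

If $k\ne0$, we fix $v$ and expand the dependence on $m'$ modulo $16$ in characters. For $p\nmid k$ we have $G_k(p)=(\frac kp)\sqrt p$ and $G_k(p^j)=0$ for $j\ge2$. In general $|G_k(p^j)|\le p^{j/2}(p^j,k)^{1/2}$. The Euler factors at $p\nmid2ak\ell$ therefore agree with those of the stated $L$-functions up to a factor $1+O(p^{2\theta-4/3})$, and $2\theta<\frac13$. The remaining primes contribute $O(|k|(a|k|\ell)^\e)$.
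\end{proof}

\subsection{Critical Multiplicative Chaos}

Set
\[J=\lfloor\tfrac1{30}\log\log T\rfloor,\qquad P=\exp(e^J),\qquad\Pi_j(t)=\prod_{p\le\exp(e^j)}L_p(\half+it)\big(1-p^{-1-2it}\big).\]
In the random model, the logarithm of the modulus of the factor at $p$ is $Y_p(t)+O(p^{-3/2})$, where
\begin{equation}\label{eqn:Yp}
Y_p(t)=\frac{b(p)\cos(t\log p)}{\sqrt p}+\frac{\big(b(p^2)-\half b(p)^2\big)\cos(2t\log p)}p
\end{equation}
is a quadratic polynomial in $\xi(p)$. By \eqref{eqn:orth},
\begin{equation}\label{eqn:Pimoments}
\E|\Pi_j(t)|^2\ll e^j,\qquad\E|\Pi_j'(t)|^2\ll e^{3j}.
\end{equation}
Each factor has fourth moment $1+O(1/p)$, so $\E|\Pi_J(t)|^4\le(\log P)^{O(1)}$, even for complex $t$ with $|\Im(t)|\le1/\log P$.

The next lemma is Harper's bound \cite{Har20} for our two models. The use of Harris's inequality in its proof follows \cite{DSW18}.

\begin{lemma}\label{lem:chaos}
Let $M_n=e^{-J}\int_\R e^{-(t-n)^2/2}|\Pi_J(t)|^2\,dt$. For $0<r<1$, we have that
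\[\E M_n^r\ll_r\Big(\frac{\log2N}{\sqrt J}\Big)^r.\]
\end{lemma}

\begin{proof}
By subadditivity, it suffices to prove this for $I=e^{-J}\int_n^{n+1}|\Pi_J(t)|^2\,dt$. For integers $a\ge1$, let $\mathcal E_a$ be the event that $|\Pi_j(t)|^2\le j^2e^{a+2j}$ for all $1\le j\le J$ and $t\in[n,n+1]$, and let $\mathcal E_0$ be empty. Since $\sup|\Pi_j|^2\le\int(|\Pi_j|^2+2|\Pi_j\Pi_j'|)$ on this interval, \eqref{eqn:Pimoments} gives $\Pb(\mathcal E_a^c)\ll e^{-a}$. We claim that
\begin{equation}\label{eqn:barrier}
\E[1_{\mathcal E_a}I]\ll\frac{a+\log2N}{\sqrt J}.
\end{equation}
The lemma follows, because H\"older's inequality gives $\E I^r\le\sum_{a\ge1}\Pb(\mathcal E_{a-1}^c)^{1-r}\E[1_{\mathcal E_a}I]^r$.

Fix $t\ne0$ in $[n,n+1]$ and put $\Lambda=\log(2+|t|+1/|t|)$. Let $\Pb_t$ be the probability measure with density proportional to $|\Pi_J(t)|^2$. The primes remain independent under $\Pb_t$. Up to $O(p^{-3/2})$, the variable $Y_p(t)$ has $\Pb_t$-mean and variance
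\[\E Y_p+2\E Y_p^2=\frac{1+\half\cos(2t\log p)}p,\qquad\E Y_p^2=\frac{1+\cos(2t\log p)}{2p}.\]
Standard bounds for $\zeta$ near the line $\Re(s)=1$ give $\sum_{p\le y}p^{-1}\cos(2t\log p)\ll\Lambda$ uniformly in $y$. Hence $\log|\Pi_j(t)|$ has mean $j+O(\Lambda)$ and variance $\frac j2+O(\Lambda)$.

Put $S_0=0$ and $S_j=\E_t\log|\Pi_j(t)|-\log|\Pi_j(t)|$. The increments $X_j=S_j-S_{j-1}$ are independent and centred, and $\E_te^{3|X_j|}\ll1$ by Hoeffding's inequality. Let $H=a+C\Lambda$ with $C$ a large constant, and let $\kappa$ be the first $j$ with $S_j<-H-\log j$. Then $\kappa>J$ on $\mathcal E_a$. It suffices to show that
\begin{equation}\label{eqn:ballot}
\Pb_t(\kappa>k)\ll H/\sqrt k\qquad(1\le k\le J),
\end{equation}
since \eqref{eqn:barrier} follows on taking $k=J$ and integrating over $t$.

We may assume that $k\ge H^2$. Then $\E_tS_k^2\asymp k$ and $\E_tS_k^4\ll k^2$, so $\E_tS_k^+\gg\sqrt k$. Both $1_{\kappa>k}$ and $(S_k+H+\log k)^+$ are increasing functions of the increments. By Harris's inequality and optional stopping,
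\[\sqrt k\,\Pb_t(\kappa>k)\ll\E_t[(S_k+H+\log k)1_{\kappa>k}]=(H+\log k)\Pb_t(\kappa>k)-\E_t[S_\kappa1_{\kappa\le k}].\]
We have $-S_\kappa\le H+\log\kappa+|X_\kappa|$ and $|X_\kappa|\le\log\kappa+\sum_j(|X_j|-\log j)^+$, and the last sum has bounded mean. Therefore
\[\sqrt k\,\Pb_t(\kappa>k)\ll H+\E_t\log\min(\kappa,k).\]
This first gives $\Pb_t(\kappa>j)\ll(H+\log j)/\sqrt j$ for all $j\le J$. It follows that $\E_t\log\min(\kappa,k)\le\sum_{j<k}\Pb_t(\kappa>j)/j\ll H$, which proves \eqref{eqn:ballot}.
\end{proof}

\begin{lemma}\label{lem:conditional}
For all $n$ and $u$, we have that $\E|\Theta_n(u)|^2\ll(\log2N)^2$. If $N\le T^{1/100}$, $|u|\le\frac14\log T$, and $Q$ is a real function of $(\xi(p))_{p\le P}$ with $\E Q^4\ll1$, then
\[\E[|\Theta_n(u)|^2Q^2]\ll(\log2N)^2\,\E[M_nQ^2]+\frac1{\log T}.\]
\end{lemma}

\begin{proof}
Let
\[B(v)=\frac1{2\pi}\int_\R k_n(\half+it)\zeta(1+2it)\Pi_J(t)e^{itv}\,dt.\]
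By \eqref{eqn:series}, $\Theta_n(u)=\sum_mb(m)m^{-1/2}B(\log\frac zm)$, where $m$ runs over the integers with no prime factor up to $P$. Condition on $x$ and on the primes up to $P$. By \eqref{eqn:orth}, the conditional mean square of $\Theta_n(u)$ is $O(\sum_m|B(\log\frac zm)|^2/m)$.

The upper bound sieve shows that the sum of $1/m$ over such $m>1$ in any interval $[y,ey]$ is $O(1/\log P)$. We bound the supremum of $B(v)e^{-inv}$ on each unit interval by Sobolev's inequality and then apply Plancherel's theorem. Since $k_n(\half+it)\zeta(1+2it)\ll e^{-(t-n)^2/2}\log2N$, the terms $m>1$ contribute $O((\log2N)^2M_n)$.

For $m=1$, we move the contour to $\Re(s)=\half-1/\log P$, where $s=\half+it$. As $z\ge T^{1/2}$, this gives $(\E|B(\log z)|^4)^{1/4}\ll T^{-1/(4\log P)}(\log T)^{O(1)}\ll1/\log T$. The second claim follows by the Cauchy--Schwarz inequality. The first follows from the same argument with $\Pi_J$ replaced by $1$, with $m$ unrestricted, and without the sieve.
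\end{proof}

\section{Twisted Moments}

We fix a sufficiently small absolute constant $\delta>0$, and then an absolute constant $\eta>0$ that is sufficiently small in terms of $\delta$. We put $U=\delta\log T$.

\subsection{The Second Moment for Eisenstein Series}

\begin{proposition}\label{prop:second}
Let $\ell,N\le T^\eta$. Then $\A[\xi(\ell)]=\E\xi(\ell)+O(T^{-3\eta})$. For $n_1,n_2\in\{n,-n\}$, put
\[\Delta(u_1,u_2)=\A[\Theta_{n_1}(u_1)\Theta_{n_2}(u_2)\xi(\ell)]-\E[\Theta_{n_1}(u_1)\Theta_{n_2}(u_2)\xi(\ell)].\]
\begin{enumerate}
\item If $u_1,u_2\le0$ and $u_1+u_2\le-2U$, then $\Delta(u_1,u_2)\ll T^{-3\eta}$.
\item If $|u_1|,|u_2|\le2U$, then $\Delta(u_1,u_2)$ is a function of $u_1+u_2$, up to $O(T^{-3\eta})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $Z$ for quantities of the form $(\ell N)^{O(1)}T^\e$, which may change from line to line. By \eqref{eqn:series}, the product of the two sums is a sum over $m_1,m_2$ with the weight
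\[\phi_{m_1,m_2}(x)=\prod_{i=1}^2(xe^{u_i})^{-\frac12}V_{n_i}\Big(\frac{m_i}{xe^{u_i}}\Big),\]
where for $\MM$ we use $V^\sharp$ in place of $V$. This weight confines $m_i$ to within a factor $Z$ of $Te^{u_i}$. We shall use the following observation: if $\mathcal K(y;\phi)$ is linear in $\phi$, then
\begin{equation}\label{eqn:dilation}
\int_0^\infty\!\!\int_0^\infty\mathcal K(m_1m_2;\phi_{m_1,m_2})\,dm_1\,dm_2\quad\text{depends only on }u_1+u_2.
\end{equation}
This follows from the substitution $m_i\mapsto e^{u_i}m_i$.

\emph{The family $\MM$.} We insert $\xi(m_2)\xi(\ell)=\sum_{d\mid(m_2^2,\ell^2)}\lambda_\omega(m_2^2\ell^2/d^2)$ and apply Lemma \ref{lem:Kuznetsov}. The diagonal terms give the expectation in the model. Up to a negligible error, $\Delta(u_1,u_2)$ is therefore
\[\sum_{d\mid\ell^2}\ \sum_{c\le Ze^{u_1+u_2}}\frac1c\sum_\pm\sum_{\substack{m_1,m_2\\ d\mid m_2^2}}S\Big(m_1^2,\frac{m_2^2\ell^2}{d^2};c\Big)e\Big(\pm\frac{2m_1m_2\ell}{cd}\Big)H^\pm_{\phi_{m_1,m_2}}\Big(\frac{m_1m_2\ell}{cd}\Big).\]
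In case (1) there are no terms. In case (2), the arithmetic factor is periodic in each $m_i$ modulo $cd\le T^{O(\delta)}$. The last factor is concentrated on $m_i=T^{1+O(\delta)}$, and each application of $m_i\,\partial/\partial m_i$ costs $T^{O(\delta)}$. After Poisson summation in $m_1$ and $m_2$, only the zero frequency is not negligible, and it has the form \eqref{eqn:dilation}.

\emph{The family $\GG$.} We use \eqref{eqn:sieve}. The identity between \eqref{eqn:Theta} and \eqref{eqn:series} holds for every $D\in\DD$, including squares, because $k_n(1)=0$. By \eqref{eqn:HB}, the terms $a>T^{\delta/2}$ contribute
\[\ll T^{-2+\e}\sum_{r>T^{\delta/2}}\ \sum_{D^*\le T^{2+\e}/r^2}\int_\R e^{-\frac12(t-n)^2}|L(\half+it,\chi_{D^*})|^2\,dt\ll ZT^{-\delta/2}.\]
To the other terms we apply \eqref{eqn:Poisson} with $m=m_1m_2\ell$. There are $O((y_1y_2)^{1/2+\e})$ pairs $m_i\le y_i$ for which $m$ is a square. By Lemma \ref{lem:Gauss}, the terms $k=0$ thus give the expectation in the model, up to $O(ZT^{-\delta/2})$.

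Integration by parts restricts the other terms to $0<|k|\le ZT^\delta e^{u_1+u_2}$. In case (1) there are none. In case (2), for each of the $T^{O(\delta)}$ pairs $a,k$, we must evaluate $\sum_{m_1,m_2}\tau_{a,k}(m_1m_2\ell)W(m_1,m_2)$. Here $W\ll T^{-2+O(\delta)}$ is concentrated on $m_i=T^{1+O(\delta)}$, and each application of $m_i\,\partial/\partial m_i$ costs $T^{O(\delta)}$. We apply Mellin inversion and Lemma \ref{lem:Gauss}, and move both contours to $\Re(s_i)=\frac23$. The residue at $(1,1)$ is $\iint W$ times a constant independent of $u_1,u_2$, and so has the form \eqref{eqn:dilation}. The remaining integrals are $O(T^{-1/3+O(\delta)})$.

The same arguments without the sums over $m_1,m_2$ give the formula for $\A[\xi(\ell)]$; there are then no off-diagonal terms.
\end{proof}

Call $w$ \emph{short} if $w=\sum_{\ell\le T^\eta}w_\ell\xi(\ell)$ with $\sum|w_\ell|\le T^\eta$. The product $\xi(\ell)\xi(p)$ is a sum of at most three terms $\xi(\ell')$ with $\ell'\le\ell p$. Since $\log P\le(\log T)^{1/30}$, a polynomial in $(\xi(p))_{p\le P}$ is short if its degree is at most $(\log P)^{25}$ and the sum of the moduli of its coefficients is at most $\exp((\log P)^{26})$.

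\begin{corollary}
Let $N\le T^\eta$ and $|u|\le U$, and let $w\ge0$ be short. Then
\begin{equation}\label{eqn:key}
\A[|\Theta_n(u)|^2w]\le3\max_{|v|\le2U}\E[|\Theta_n(v)|^2w]+O(T^{-\eta}).
\end{equation}
Moreover, for every real $u$,
\begin{equation}\label{eqn:L2}
\|\Theta_n(u)\|_2\ll\log2N.
\end{equation}
\end{corollary}

\begin{proof}
Up to $O(T^{-\eta})$, part (2) of the proposition gives
\[(\A-\E)[\Theta_n(u)\Theta_{-n}(u)w]=(\A-\E)[\Theta_n(u+U)\Theta_{-n}(u-U)w].\]
With the same error, \eqref{eqn:FE}, \eqref{eqn:convexity}, and part (1) give
\begin{align*}
\A[\Theta_n(u+U)\Theta_{-n}(u-U)w]&=-\A[\Theta_{-n}(-u-U)\Theta_{-n}(u-U)w]\\
&=-\E[\Theta_{-n}(-u-U)\Theta_{-n}(u-U)w].
\end{align*}
Thus $\A[|\Theta_n(u)|^2w]$ is a signed sum of three expectations, and the Cauchy--Schwarz inequality gives \eqref{eqn:key}. By Lemma \ref{lem:conditional}, the bound \eqref{eqn:L2} follows from \eqref{eqn:key} for $|u|\le U$ and from part (1) for $u\le-U$. It then follows from \eqref{eqn:FE} for $u\ge U$.
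\end{proof}

\subsection{The First Moment for Cusp Forms}

For the family $\MM$, we have the identity
\begin{equation}\label{eqn:expansion}
L_\omega(s,f)=L(2s,\ad f)\sum_{r,m\ge1}\frac{\mu(r)^2\lambda_f(m)\xi(rm)}{(r^2m)^s}.
\end{equation}
To check this, let $X=p^{-s}$, let $\beta^{\pm1}$ be the Satake parameters of $f$, and put $d(Y)=1-(\xi(p)-1)Y+Y^2$. Then $\sum_j\xi(p^j)Y^j=(1+Y)/d(Y)$, so the Euler factor of the double sum is
\[\frac1{\beta-\beta^{-1}}\sum_\pm\pm\frac{(\beta^{\pm1}+X)(1+\beta^{\pm1}X)}{d(\beta^{\pm1}X)}=\frac{(1+\beta X)(1+\beta^{-1}X)(1-X^2)}{d(\beta X)d(\beta^{-1}X)}=\frac{L_p(s,f)}{L_p(2s,\ad f)}.\]
In particular $\E L_p(s,f)=L_p(2s,\ad f)$ for $\MM$. For $\GG$, a direct calculation gives
\[\E L_p(s,f)=\frac{1+p(1-p^{-4s})L_p(2s,\ad f)}{p+1}.\]
In both cases, $\Lf(s,\ell)\coloneqq\E[\xi(\ell)\prod_pL_p(s,f)]$ is $L(2s,\ad f)$ times an Euler product that converges absolutely for $\Re(s)\ge\frac38$. It is therefore holomorphic and $O((\ell t_f(1+|s|))^{O(1)})$ there, and $0<\Lf(\half,1)\ll t_f^\e$.

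\begin{proposition}\label{prop:first}
Let $f\in\BB^+$. If $\ell,t_f\le T^\eta$, then
\[\A[L_\omega(\half,f)\xi(\ell)]=2\Lf(\half,\ell)+O(T^{-3\eta}).\]
If $t_f\le T^{0.51}$, then $\A[L_\omega(\half,f)]\ll T^\e t_f^{3/5}$.
\end{proposition}

\begin{proof}
The root number is $1$. With $\gamma_f(s)=\pi^{-s}\prod_\pm\Gamma(\frac14+\frac{s\pm it_f}2)/\Gamma(\frac14\pm\frac{it_f}2)$, we have that
\begin{equation}\label{eqn:AFE}
L_\omega(\half,f)=\frac1{\pi i}\int_{(\frac12+\e)}L_\omega(\half+s,f)x^{2s}\gamma_f(s)e^{s^2}\,\frac{ds}s+O(T^{-1+\e}t_f^{5/2}).
\end{equation}
There is no error term for $\GG$. For $\MM$, it comes from \eqref{eqn:convexity} and from replacing the ratio of the other four gamma factors by $x^{2s}(1+O((|s|^3+|s|t_f^2)x^{-2}))$. The Dirichlet series in \eqref{eqn:AFE} may be truncated at $T^{2+\e}t_f$.

The expectation of the integral in the model is the same integral with $\Lf(\half+s,\ell)\E x^{2s}$ in place of $L_\omega(\half+s,f)x^{2s}$. Moving the contour to $\Re(s)=-\frac18$ gives the stated main term, with an acceptable error. On the line $\Re(s)=\e$, we see that it is $O(T^\e)$ for $\ell=1$ and $t_f\le T^{0.51}$.

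For $\MM$, we insert \eqref{eqn:expansion} and apply Lemma \ref{lem:Kuznetsov} with $a=r^2m^2$, $b=\ell^2$, $Z=T^\e$, and $C=\ell t_fT^{O(\e)}$. The function $m\mapsto S(r^2m^2,\ell^2;c)e(\pm2rm\ell/c)$ has period $c$ and is bounded by $c$. It is therefore a combination of additive characters with coefficients of total modulus at most $c^{3/2}$. Uniformly in $\alpha\in\R$, we have Wilton's bound $\sum_{m\le y}\lambda_f(m)e(\alpha m)\ll y^{1/2+\e}t_f^{1+\e}$ (see \cite[Theorem 1.2]{God13}). By partial summation, the off-diagonal terms are
\[\ll T^\e\sum_{r\le T^2}\frac1r\sum_{c\le C}c^{\frac12}\cdot t_f\cdot\frac1T\cdot\frac Cc\ll T^{-1+\e}\ell^{3/2}t_f^{5/2}.\]
This proves both claims, since $T^{-1}t_f^{5/2}\le t_f^{3/5}$ for $t_f\le T^{0.51}$.

For $\GG$, the second claim follows from \eqref{eqn:HB}. For the first, we apply \eqref{eqn:sieve} to the right-hand side of \eqref{eqn:AFE} and argue as in Proposition \ref{prop:second}, now with $Z=(\ell t_f)^{O(1)}T^\e$. The terms $a>T^{\delta/2}$ contribute $O(ZT^{-\delta/2})$, by \eqref{eqn:HB} on the line $\Re(s)=\e$ in \eqref{eqn:AFE}. The terms $k=0$ give the expectation in the model with the same error, by \eqref{eqn:standard}. In the remaining terms, $0<|k|\le ZT^\delta$, and the sum over $m$ has a smooth weight of size $T^{-2+O(\delta)}$ concentrated on $m=T^{2+O(\delta)}$. The second Dirichlet series in Lemma \ref{lem:Gauss} has no pole, so these terms are $O(T^{-2/3+O(\delta)})$.
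\end{proof}

\section{Low Moments of Weyl Sums}

In this section $1\le q<2$ is fixed, and implied constants may depend on $q$.

\subsection{Eisenstein Series}

Let $Y(t)=\sum_{p\le P}Y_p(t)$, with $Y_p$ as in \eqref{eqn:Yp}. Being a polynomial in the $\xi(p)$, this is defined on the family as well as in the model.

\begin{lemma}\label{lem:approx}
Let $\mathbf Y=(Y(t_1),\ldots,Y(t_K))$ with $K\le(\log P)^4$ and $t_j\in\R$. Let $\Psi:\R^K\to\R$ be bounded by $\log P$ and $(\log P)$-Lipschitz for the supremum norm. There are real polynomials $Q,\rho$ in $(\xi(p))_{p\le P}$ such that $Q$, $Q^2$, and $\rho^2$ are short,
\[|\Psi(\mathbf Y)-Q|\le\frac1{\log P}+\rho\quad\text{identically},\qquad\E\rho^4\le\frac1P.\]
Consequently $\|\Psi(\mathbf Y)-Q\|_2\ll1/\log P$ and $\A[\Psi(\mathbf Y)]=\E\Psi(\mathbf Y)+O(1/\log P)$.
\end{lemma}

\begin{proof}
Fix a probability density $\upsilon$ on $\R$ with finite first moment and of exponential type at most $1$. Put $\Omega=(\log P)^7$, and convolve $\Psi$ with $\prod_j\Omega\upsilon(\Omega y_j)$. This changes $\Psi$ by $O(K\log P/\Omega)$, which is less than $1/\log P$. By Bernstein's inequality, the partial derivatives of order $i$ of the convolution are at most $\Omega^i\log P$.

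Let $d=2\lceil(\log P)^{24}\rceil$, and let $Q$ be the Taylor polynomial of degree $d-1$ of the convolution at the origin, evaluated at $\mathbf Y$. The remainder is at most
\[\rho\coloneqq\frac{(\Omega K)^d\log P}{d!}\sum_{j=1}^KY(t_j)^d.\]
In the model, $\E Y(t)\ll J$ and $Y_p(t)\ll p^{-1/2}$, so Hoeffding's inequality gives $\E Y(t)^{4d}\le(CdJ^2)^{2d}$ for an absolute constant $C$. Since $\Omega KJ=o(\sqrt d)$, we obtain $\E\rho^4\le e^{-d}\le1/P$. The polynomials $Q,Q^2,\rho^2$ have degree at most $4d$ and coefficients of total modulus $P^{O(d)}$, so they are short. The last assertions follow from Proposition \ref{prop:second}.
\end{proof}

\begin{proposition}\label{prop:Eis}
For $N\le T^\eta$ and $|u|\le U$, we have that $\|\Theta_n(u)\|_q\ll(\log2N)^2J^{-1/4}$.
\end{proposition}

\begin{proof}
Let $t_j=n+j(\log P)^{-2}$ for $|j|\le(\log P)^3$, and put
\[M'=\frac{e^{-J}}{(\log P)^2}\sum_je^{-\frac12(t_j-n)^2}e^{2Y(t_j)}.\]
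In the model $e^{2Y(t)}\asymp|\Pi_J(t)|^2$, so $M'$ is comparable to a Riemann sum for $M_n$. By \eqref{eqn:Pimoments}, this Riemann sum differs from $M_n$ by $O(1/\log P)$ in mean. Hence $\E M'\ll1$, and Lemma \ref{lem:chaos} gives
\begin{equation}\label{eqn:Mprime}
\E(\sqrt JM')^{q/2}\ll\log2N.
\end{equation}
Define
\[\mathfrak m=\min\big(1+\sqrt JM',\,J^{\frac1{2-q}}\big),\qquad\Psi=\mathfrak m^{\frac{q-2}4},\]
so that $J^{-1/4}\le\Psi\le1$. As $\log\mathfrak m$ is a $2$-Lipschitz function of the $Y(t_j)$, Lemma \ref{lem:approx} applies to both $\Psi$ and $\mathfrak m^{q/2}$. For the latter, it shows with \eqref{eqn:Mprime} that
\begin{equation}\label{eqn:Psiinv}
\A\big[\Psi^{-\frac{2q}{2-q}}\big]=\A[\mathfrak m^{q/2}]\ll\log2N.
\end{equation}

Let $Q,\rho$ be the polynomials attached to $\Psi$. Then $\E Q^4\ll1$ and $Q^2\ll\Psi^2+(\log P)^{-2}+\rho^2$. Since $\Psi^2\le(\sqrt JM')^{q/2-1}+J^{-1/2}$, the bound \eqref{eqn:Mprime} gives
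\[\E[M_n\Psi^2]\ll\E[M'\Psi^2]+\frac1{\log P}\ll\frac{\log2N}{\sqrt J}.\]
Also $\E[M_n\rho^2]\le(\log P)^{O(1)}P^{-1/2}$ by the Cauchy--Schwarz inequality. We now apply \eqref{eqn:key} with $w=Q^2$, followed by Lemma \ref{lem:conditional}, and obtain
\begin{equation}\label{eqn:weighted}
\A[|\Theta_n(u)|^2Q^2]\ll\frac{(\log2N)^3}{\sqrt J}.
\end{equation}

On the set where $|\Psi-Q|\le\half J^{-1/4}$, we have $|\Theta_n(u)|\le2|\Theta_n(u)Q|\Psi^{-1}$. By H\"older's inequality, \eqref{eqn:Psiinv}, and \eqref{eqn:weighted}, this set contributes $O((\log2N)^2J^{-1/4})$ to the norm. Its complement has $\A$-measure $O(J^{1/2}e^{-2J})$ by Lemma \ref{lem:approx}, so its contribution is acceptable by H\"older's inequality and \eqref{eqn:L2}.
\end{proof}

\subsection{Cusp Forms}

\begin{proposition}\label{prop:cusp}
For $f\in\BB^+$ with $t_f\le J$, we have that $\|L_\omega(\half,f)^{1/2}\|_q\ll J^{-2}$.
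\end{proposition}

\begin{proof}
Put $Y_f=\sum_{p\le P}\lambda_f(p)\xi(p)p^{-1/2}$ and $v=\sum_{p\le P}\lambda_f(p)^2/p$. We first show that $v\gg J$. Let $\alpha=J^2e^{-J}$. For $\sigma\in\{1+\frac\alpha2,1+\alpha\}$, we have $L(\sigma,\ad f)=L(1,\ad f)+O(\alpha J^{O(1)})$, and hence
\[\sum_p\frac{\lambda_f(p)^2}{p^\sigma}=\log\big(\zeta(\sigma)L(\sigma,\ad f)\big)+O(1)=J+O(\log J).\]
Comparing the two values of $\sigma$, we see that the primes $p>P$ contribute $O(P^{-\alpha/2}J)=o(1)$ when $\sigma=1+\alpha$. Thus $v\gg J$.

In the model, $L_p(\half,f)$ is positive and equals $1+\lambda_f(p)\xi(p)p^{-1/2}+O(p^{2\theta-1})$. Let $\E^*$ be expectation for the density proportional to $\prod_{p\le P}L_p(\half,f)$. The primes remain independent, and $\E^*Y_f=v+O(1)$ because $3\theta<\half$. For each fixed integer $k\ge1$, Hoeffding's inequality gives $\E Y_f^{2k}\ll v^k$ and $\E^*(Y_f-v)^{2k}\ll v^k$. Both polynomials are short, so Propositions \ref{prop:second} and \ref{prop:first} give
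\[\A[Y_f^{2k}]\ll v^k,\qquad\A[L_\omega(\half,f)(Y_f-v)^{2k}]=2\Lf(\half,1)\E^*(Y_f-v)^{2k}+O(T^{-\eta})\ll Jv^k.\]
The set where $Y_f>v/2$ therefore has measure $O(J^{-k})$, while $\A[L_\omega(\half,f)1_{Y_f\le v/2}]\ll J^{1-k}$. Since $\A[L_\omega(\half,f)]\ll J$, the claim follows from H\"older's inequality on each of the two sets, with $k$ large in terms of $q$.
\end{proof}

\section{Proofs of Theorems \ref{thm:Duke} and \ref{thm:QUE}}

The next inequality takes the place of the Berry--Esseen inequality.

\begin{lemma}\label{lem:W1}
For $\omega=D$ or $g$ with $T\le x\le2T$, we have that
\[x^{\frac12}L_\omega(1)\Wscr_1(\nu_\omega,\nu)\ll T^{-0.004}+\mathcal C_\omega+\mathcal R_\omega+\sum_{N\le T^\eta}N^{-\frac65}\int_\R\frac{|\Theta_n(u)|}{1+u^2}\,du,\]
where the sum is over $n\in\Z$ and
\[\mathcal C_\omega^2=\sum_{t_f\le T^{0.51}}\frac{|\sigma_\omega(f)|^2}{t_f^2},\qquad\mathcal R_\omega^2=\int_{\frac12T^\eta\le|t|\le T^{0.51}}\frac{|\sigma_\omega(E(\cdot,\half+it))|^2}{t^2}\,dt.\]
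\end{lemma}

\begin{proof}
Let $F$ be $1$-Lipschitz. We may assume that $F(i)=0$, so that $F(z)\ll\log(2+\Im z)$ on the standard fundamental domain. Put $\widehat F(t)=\langle F,E(\cdot,\half+it)\rangle$. The Dirichlet energy of $F$ is at most $\frac\pi3$, whence
\begin{equation}\label{eqn:energy}
\sum_ft_f^2|\langle F,f\rangle|^2+\int_\R(1+t^2)|\widehat F(t)|^2\,dt\ll1.
\end{equation}
Let $h(t)=\exp(-(t^2+\frac14)/2S^2)$ with $S=T^{0.505}$. Convolution with the corresponding heat kernel changes $F$ by $O(1/S)$ uniformly \cite[Sections 2 and 3]{Hum25}. Since $L_\omega(1)\ll T^\e$, the spectral expansion gives
\[\sigma_\omega(F)=\sum_fh(t_f)\langle F,f\rangle\sigma_\omega(f)+\frac1{4\pi}\int_\R h(t)\widehat F(t)\sigma_\omega(E(\cdot,\half+it))\,dt+O(T^{-0.004}).\]
The Weyl sums are polynomially bounded, so spectral parameters beyond $T^{0.51}$ are negligible. By \eqref{eqn:energy}, the sum over $f$ is $O(\mathcal C_\omega)$.

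Choose $\varphi\in C_c^\infty(-1,1)$ with $\sum_n\varphi(t-n)=1$, and insert this partition of unity in the integral. By \eqref{eqn:energy}, the terms with $N>T^\eta$ together contribute $O(\mathcal R_\omega)$. In the other terms we use \eqref{eqn:WeylEis} and replace $R_\omega(\half+it)$ by $x^{it}$, at a total cost of $O(T^{-1})$. The $n$-th integral becomes
\[\int_\R G_n(t)k_n(\half+it)L_\omega(\half+it)x^{it}\,dt=\int_\R\widehat{G_n}(u)\Theta_n(u)\,du,\]
where $\widehat{G_n}(u)=\int_\R G_n(t)e^{-itu}\,dt$ and
\[G_n(t)=\varphi(t-n)h(t)\widehat F(t)\frac{\gamma(\half+it)}{k_n(\half+it)}.\]
The function $G_n$ is smooth, since $\gamma$ and $k_n$ both have a simple zero at $\half$. It remains to show that $G_n$ has Sobolev norm $\|G_n\|_{H^2}\ll N^{-6/5}$ uniformly in $F$.

Let $I=[n-1,n+1]$. By Stirling's formula, the convexity bound for $\zeta(s)$, and the classical bounds for $1/\zeta(2s)$, the quotient $\gamma/k_n$ and its first two derivatives are $O(N^{-1/4+\e})$ on $I$. By \eqref{eqn:energy}, $\|\widehat F\|_{L^2(I)}\ll1/N$.

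The Fourier expansion of $E(z,s)$ and the zero-free region for $\zeta$ show that $E(z,s)$ is holomorphic for $|\Re(s)-\half|\le c/\log(2+|s|)$. In this region it is $O(|s|^A(\Im z)^{2/3})$ on the fundamental domain, with absolute constants $c,A>0$. Cauchy's formula then gives $\|\widehat F\|_{H^j(I)}\ll_jN^{A+1}$ for every $j$. Taking $j$ large, we obtain
\[\|\widehat F\|_{H^2(I)}\ll_j\|\widehat F\|_{L^2(I)}^{1-2/j}\|\widehat F\|_{H^j(I)}^{2/j}\ll N^{-1+\e}.\]
Hence $\|G_n\|_{H^2}\ll N^{-5/4+\e}$, as required.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:Duke} and \ref{thm:QUE}]
Put $W_\omega=x^{1/2}L_\omega(1)\Wscr_1(\nu_\omega,\nu)$. For the upper bounds, we restrict all norms to $\omega=D$ or $g$ with $T\le x\le2T$. By H\"older's inequality we may assume that $1\le q\le2$. We estimate each term in Lemma \ref{lem:W1}.

For $\frac12T^\eta\le|t|\le T^{0.51}$, we have $\|L_\omega(\half+it)\|_2\ll T^\e$. For $\GG$ this is \eqref{eqn:HB}. For $\MM$ it follows from the bound $\sum_{t_g\asymp T}|L(\half+it,\ad g)|^2\ll T^{2+\e}$ of Khan and Young \cite[Theorem 1.1]{KY23}. Since $\gamma(\half+it)\ll1$, we deduce that $\|\mathcal R_\omega\|_2\ll T^{-\eta/3}$.

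Only $f\in\BB^+$ contribute to $\mathcal C_\omega$. By \eqref{eqn:Weylcusp}, Proposition \ref{prop:first}, and \eqref{eqn:standard}, for $1\le Y\le T^\eta$,
\begin{align*}
\sum_{Y<t_f\le T^{0.51}}\frac{\|\sigma_\omega(f)\|_2^2}{t_f^2}&\ll\sum_{t_f>Y}\frac{L(\half,f)}{t_f^{3-\e}}+T^\e\sum_{t_f>T^\eta}\frac{L(\half,f)}{t_f^{12/5}}\ll Y^{-1+\e}+T^{-\eta/3}.
\end{align*}
The choice $Y=1$ gives $\|\mathcal C_\omega\|_2\ll1$. For $q<2$, we take $Y=J$ and use Proposition \ref{prop:cusp} for the remaining forms, which gives
\[\|\mathcal C_\omega\|_q\ll J^{-\frac12+\e}+J^{-2}\sum_{t_f\le J}t_f^{-\frac32+\e}L(\half,f)^{\frac12}\ll J^{-\frac12+\e}.\]

To the last term in Lemma \ref{lem:W1} we apply Minkowski's inequality. Its norm is $O(1)$ for $q=2$ by \eqref{eqn:L2}. For $q<2$, we use Proposition \ref{prop:Eis} when $|u|\le U$ and \eqref{eqn:L2} when $|u|>U$, and find that its norm is $O(J^{-1/4}+U^{-1})$.

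Since $J\asymp\log\log T$, we have shown that $\|W_\omega\|_2\ll1$ and that $\|W_\omega\|_q\ll_q(\log\log T)^{-1/4}$ for $q<2$. Summing over dyadic ranges of $x$ gives all of the upper bounds.

For the lower bounds, fix $f\in\BB^+$. As $f$ is Lipschitz, \eqref{eqn:Weylcusp} gives $W_\omega^2\gg_fL_\omega(\half,f)$ for large $x$. By Proposition \ref{prop:first}, $\A[L_\omega(\half,f)]\to2\Lf(\half,1)>0$. The Eisenstein members of $\MM$ contribute
\[\ll_fT^{-2+\e}\int_{|\tau|\le T^{1+\e}}|L(\half+2i\tau,f)|^2\,d\tau\ll_fT^{-1+\e}\]
to this average, by the mean value theorem for Dirichlet polynomials. Thus the average of $W_\omega^2$ over the other members is $\gg1$. By the upper bound for $q=2$, the members with $x>CT$ contribute $O(e^{-C/2})$. Taking $C$ to be a large constant and rescaling $T$ completes the proof.
\end{proof}

\end{document}
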